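# Second-order rectifiability of varifolds and of the jump set under higher-order regularisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the jump set of an image regularised by total generalised variation (TGV) of any order is covered, up to a null set, by countably many $C^2$ hypersurfaces. This holds in every dimension $m$ for $L^1$ fidelity and for smoothing inverse problems. For $L^2$ denoising of bounded data it holds if $m\le3$ or if the solution is locally bounded. Nothing is assumed of the second-order variable. We also prove a converse for $m\le 3$: as the regularisation weight vanishes, an edge of the data is recovered as an exact jump if and only if it is $C^2$-rectifiable. The rectifiability results come from a general theorem on positive semidefinite measures with controlled divergence. It also shows that every rectifiable varifold of locally bounded first variation is $C^2$-rectifiable, in any codimension and with arbitrary real multiplicity. This removes the integrality hypothesis from the rectifiability part of Menne's theorem. The proof extends to anisotropic hypersurfaces.

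## 1 Introduction

Valkonen [24, 25] used Lipschitz pushforwards to study the jump set $J_u$ of a solution to
$$\min_{u\in \mathrm{BV}(\Omega)}\ \int_\Omega\phi(|f-u|)\,dx+R(u),\qquad\Omega\subset\mathbb R^m. \tag{P}$$
His target was the containment
$$\mathcal H^{m-1}(J_u\setminus J_f)=0. \tag{J}$$
For total variation (TV), this is due to Caselles, Chambolle and Novaga [10]. For TGV [7], it is obtained in [25] when $u$ is locally bounded and the second-order variable $w$ satisfies two further regularity conditions. Chambolle and Łasica [12] later simplified the technique and treated a smoothed TGV.

Containment is only part of a description of $J_u$. It fails for $L^1$ fidelity, and it has no meaning when $f$ is an indirect measurement. Nor does it say which edges of $f$ are kept. For TV, one turns to the level sets of $u$, which have bounded mean curvature [2, 11, 13]. TGV has no co-area formula, and the explicit descriptions of its solutions in [8, 19] are one-dimensional.

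We prove the following.

1. The jump set of a TGV-regularised solution is $C^2$-rectifiable (Theorem 4.1).
2. In denoising with a vanishing weight, both traces of the solution converge to those of $f$ on every $C^2$ hypersurface. Hence TGV keeps precisely the $C^2$-rectifiable edges (Theorem 5.1 and Corollary 5.1).
3. Every rectifiable varifold of locally bounded first variation is $C^2$-rectifiable. The same holds for hypersurfaces and an elliptic anisotropic first variation (Corollaries 3.1 and 3.2).

The link between the first and third statements is the measure
$$T_z=(I-\nu\otimes\nu)|z|,\qquad z=Du-w=\nu|z|.$$
We use it in place of the level sets. It behaves like a varifold, and we show that it has a controlled first variation.

Existing theorems on varifolds do not apply to $T_z$. Following work of Schätzle [21], Menne [18] proved $C^2$-rectifiability for *integral* varifolds of locally bounded first variation. Santilli [20] allowed real multiplicities with a uniform lower bound, provided that the mean curvature is bounded. Kolasiński and Santilli [16] treated hypersurfaces with bounded anisotropic mean curvature, under a hypothesis on the support. For divergence-free measures in the plane, one can appeal to Alberti's theorem on convex functions [1]. Our multiplicity $|u^+-u^-|$ has no lower bound, $T_z$ has a diffuse part, and its first variation is not known to be a measure. To our knowledge, the third statement is new as well.

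The idea is as follows. If a graph $\gamma$ carries a positive semidefinite measure with controlled divergence, then after a blow-up Kato's inequality [15] gives, roughly,
$$\int\operatorname{sign}(g-\gamma)\,\Delta g\,dx'\le\text{small terms} \tag{1.1}$$
for all small $g$ with bounded Hessian. We choose $g$ to solve the two-phase obstacle problem $\Delta g=\operatorname{sign}(g-\gamma)$, an equation of the type studied in [26], and truncate its Hessian. The left side of (1.1) then measures the set $\{g\neq\gamma\}$. So $g$ equals $\gamma$ on most of the disc. No decay rate is needed, because (1.1) does not see the size of $g-\gamma$.

Section 2 collects notation. Section 3 contains the general theorem and its consequences for varifolds. Section 4 applies it to higher-order regularisers, and Section 5 treats the limit of vanishing regularisation. Section 6 lists what we have not proved.

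## 2 Notations and useful facts

### 2.1 Basic notations

Throughout, $1\le n<m$ and $\Omega\subset\mathbb R^m$ is open. We write $B'$ for the unit ball of $\mathbb R^n$, and $|Z|$ for the Lebesgue measure of a set $Z$. We put $(\nabla X)_{ij}=\partial_jX_i$, $A:B=\sum A_{ij}B_{ij}$ and $\operatorname{sign}0=0$. The class of smooth nondecreasing functions $\vartheta:\mathbb R\to[-1,1]$ is denoted by $\mathcal S$.

A Borel set is *$C^2$-rectifiable* [4] if countably many $n$-dimensional $C^2$ submanifolds cover $\mathcal H^n$-almost all of it. It is *purely $C^2$-unrectifiable* if it meets each such submanifold in a null set. By exhaustion, a Borel set of $\sigma$-finite measure splits into one set of each kind.

A $C^{1,1}$ graph is $C^2$-rectifiable [14, 3.1.15]. In contrast, the graph of a $C^1$ function $\gamma(x_1)$ is purely $C^2$-unrectifiable if $\gamma'$ is nowhere approximately differentiable.

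### 2.2 Densities and truncation

Let $\mu\ge0$ be a Radon measure and $K$ a Borel set. By [3, (2.40), (2.41)], at $\mathcal H^n$-a.e. $x\in K$ we have, as $r\searrow0$,
$$\mu(B(x,r))=O(r^n),\qquad \mu(B(x,r)\setminus K)=o(r^n). \tag{2.1}$$

We use the Lusin-type truncation of Calderón, Zygmund and Liu [9, 17].

**Lemma 2.1.** *For $v\in W^{2,2}(\mathbb R^n)$ and $M>0$, there exists $g\in W^{2,\infty}(\mathbb R^n)$ with*
$$\|g\|_{W^{2,\infty}}\le C_nM,\qquad |\{g\ne v\}|\le C_nM^{-2}\|v\|^2_{W^{2,2}}.$$

Here $g$ is the Whitney extension [22, Ch. VI] of $v$ from the set where the maximal function of $|v|+|\nabla v|+|\nabla^2v|$ is at most $M$.

### 2.3 Functions of bounded deformation

We follow [3] for BV, and [5, 23] for vector and symmetric tensor fields of bounded deformation. The symmetrised gradient is $Ew$, and $\|w\|_{\mathrm{BD}}=\|w\|_1+|Ew|(\Omega)$. On bounded Lipschitz domains, BD embeds continuously in $L^{m/(m-1)}$ and compactly in $L^1$.

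**Lemma 2.2.** *Let $U$ be open and $0\le\zeta\in C_c^1(U)$. Let $y\in C^1(U)$ satisfy $|\nabla y-e|\le1/4$ for a unit vector $e$. Then*
$$\int\zeta\,\vartheta'(y)|w|\,dx\le C_\zeta\|w\|_{\mathrm{BD}(U)},\qquad(w\in\mathrm{BD}(U),\ \vartheta\in\mathcal S).$$

*Proof.* By mollification we may take $w$ smooth. If $|\xi|=1$ and $\xi\cdot e\ge1/2$, then $\partial_\xi y\ge1/4$. Since $\partial_\xi(w\cdot\xi)=Ew\,\xi\cdot\xi$, integration by parts gives
$$\frac14\int\zeta\vartheta'(y)|w\cdot\xi|\le\int\partial_\xi(\vartheta(y))\,\zeta|w\cdot\xi|\le\int|\nabla\zeta||w|+\zeta|Ew|.$$
Sum over a basis of such vectors $\xi$. ∎

Applied to $w=ve$, the lemma also covers scalar functions $v\in\mathrm{BV}(U)$.

On a bounded Lipschitz domain, TGV of order $k\ge2$ with weights $\alpha_j>0$ is
$$\mathrm{TGV}^k_{\vec\alpha}(u)=\min\sum_{j=0}^{k-1}\alpha_j|Ew_j-w_{j+1}|(\Omega),\qquad w_0=u,\quad w_k=0. \tag{2.2}$$
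The minimum is over symmetric $j$-tensor fields $w_j$ of bounded deformation, and it is attained [6]. Any minimiser satisfies
$$\sum_{j=0}^{k-1}\|w_j\|_{\mathrm{BD}}\le C\big(\|u\|_1+\mathrm{TGV}^k_{\vec\alpha}(u)\big). \tag{2.3}$$
Otherwise, there would be a sequence with left side one and with the bracket on the right tending to zero. A subsequence converges in $L^1$. The limit has $w_0=0$ and $w_{j+1}=Ew_j$, so it vanishes. But then also $|Ew_j|(\Omega)\to0$, which is a contradiction.

## 3 Problem statement

### 3.1 Admissible stresses and Kato comparability

**Definition 3.1.** Let $T$ be a Radon measure on $\Omega$ with values in the symmetric positive semidefinite $m\times m$ matrices. We call $T$ an *admissible stress in dimension $n$* if
$$\int\nabla X:dT\le\int|X|\,d\mu+\int|\nabla X||w|\,dx,\qquad(X\in C^1_c(\Omega;\mathbb R^m)), \tag{3.1}$$
for some Radon measure $\mu\ge0$ and some $w\in\mathrm{BD}_{\rm loc}(\Omega)$. We require $w=0$ unless $n=m-1$.

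With $w=0$, this says that $\operatorname{div}T$ is a measure. The last term in (3.1) is there for TGV.

Let $\Gamma$ be an $n$-dimensional $C^1$ submanifold and $x_0\in\Gamma$. We choose orthonormal coordinates $(x',x'')\in\mathbb R^n\times\mathbb R^{m-n}$, centred at $x_0$, in which the tangent plane is $\{x''=0\}$. Near $x_0$, the set $\Gamma$ is the graph of some $\gamma=(\gamma^1,\dots,\gamma^{m-n})$. The blow-ups $\gamma_r(x')=\gamma(rx')/r$ tend to zero in $C^1$ on bounded sets.

**Definition 3.2.** We say that $\Gamma$ is *Kato comparable at $x_0$* if there is a symmetric positive definite $n\times n$ matrix $A$ such that
$$\limsup_{i\to\infty}\int_{B'}\zeta\,\vartheta_i(g_i-\gamma^j_{r_i})\,A:\nabla^2g_i\,dx'\le0. \tag{3.2}$$
This is required for every $j$, every $0\le\zeta\in C_c^\infty(B')$, all $r_i\searrow0$ and $\vartheta_i\in\mathcal S$, and all $g_i\in C^\infty(\mathbb R^n)$ with $\|g_i\|_{C^1}\to0$ and $\sup_i\|\nabla^2g_i\|_\infty<\infty$.

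### 3.2 Second-order rectifiability

**Theorem 3.1.** *Let $T$ be an admissible stress in dimension $n$, and let $\Sigma\subset\Omega$ be a countably $\mathcal H^n$-rectifiable Borel set. Suppose that $T\llcorner\Sigma=A\,\mathcal H^n\llcorner\Sigma$, where the range of $A(x)$ is the tangent plane of $\Sigma$ at $\mathcal H^n$-a.e. $x\in\Sigma$. Then $\Sigma$ is $C^2$-rectifiable.*

**Remark 3.1.** No structure is imposed on $T$ outside $\Sigma$. The condition on the range cannot be dropped. For any rectifiable curve $c\subset\mathbb R^2$, the measure $e_1\otimes e_1\,\mathcal H^2\llcorner(\mathbb R\times c)$ is divergence-free in $\mathbb R^3$.

We first construct the test functions for (3.2).

**Lemma 3.1.** *Let $A$ be symmetric positive definite, let $\gamma_i\to0$ in $L^1(B')$, and let $M\ge1$. There exist $g_i\in W^{2,\infty}(\mathbb R^n)$ with $\|g_i\|_{C^1}\to0$ and $\|\nabla^2g_i\|_\infty\le CM$, such that for every measurable $0\le\zeta\le1$,*
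$$\int_{B'\cap\{g_i\ne\gamma_i\}}\zeta\,dx'\le\int_{B'}\zeta\operatorname{sign}(g_i-\gamma_i)\,A:\nabla^2g_i\,dx'+\frac CM+o(1). \tag{3.3}$$
*The constant $C$ depends only on $n$ and $A$.*

*Proof.* Choose $0<\eta_i\le C$ with $\eta_i\to0$ and $\eta_i^4\ge\|\gamma_i\|_{L^1(B')}$, discarding finitely many indices if necessary. Let $v_i$ minimise
$$\int_{\mathbb R^n}\Big(\frac12A\nabla v\cdot\nabla v+\frac{v^2}{2\eta_i^2}\Big)dx'+\int_{B'}|v-\gamma_i|\,dx'$$
over $H^1(\mathbb R^n)$. Comparison with $v=0$ gives
$$\|v_i\|_2\le\sqrt2\,\eta_i^3,\qquad\|\nabla v_i\|_2\le C\eta_i^2.$$
The optimality condition is
$$A:\nabla^2v_i=\eta_i^{-2}v_i+\sigma_i,$$
where $|\sigma_i|\le\chi_{B'}$ and $\sigma_i=\operatorname{sign}(v_i-\gamma_i)$ a.e. on $B'\cap\{v_i\ne\gamma_i\}$. The right side is bounded in $L^2$. The Fourier transform therefore gives $\|\nabla^2v_i\|_2\le C$.

The function $\eta_i^{-2}v_i(\eta_i\,\cdot)$ has squared $W^{2,2}$ norm at most $C\eta_i^{-n}$. We apply Lemma 2.1 to it and scale back. This produces $g_i$ with
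$$|g_i|\le CM\eta_i^2,\qquad|\nabla g_i|\le CM\eta_i,\qquad|\nabla^2g_i|\le CM,\qquad|\{g_i\ne v_i\}|\le CM^{-2}.$$

On $\{g_i=v_i\}$ the two Hessians agree almost everywhere. On this part of $B'$ we thus have
$$\operatorname{sign}(g_i-\gamma_i)\,A:\nabla^2g_i\ge\chi_{\{g_i\ne\gamma_i\}}-\eta_i^{-2}|v_i|,$$
and the last term tends to zero in $L^2$. The set $\{g_i\ne v_i\}$ contributes at most $CM\cdot CM^{-2}$ to either integral in (3.3). ∎

**Proposition 3.1.** *Let $K\subset\Gamma$ be a Borel set. If $\Gamma$ is Kato comparable at $\mathcal H^n$-a.e. point of $K$, then $K$ is $C^2$-rectifiable.*

*Proof.* Suppose not. After passing to a subset, we may assume that $K$ is purely $C^2$-unrectifiable and has positive measure. Choose a density point $x_0\in K$ at which $\Gamma$ is Kato comparable. Fix $r_i\searrow0$ and set
$$K_i=\{x'\in B':r_i(x',\gamma_{r_i}(x'))\in K\}.$$
Then $|B'\setminus K_i|\to0$.

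Inequality (3.2) remains true with $\vartheta_i=\operatorname{sign}$ and with $g_i\in W^{2,\infty}$ subject to the same bounds. Indeed, for each fixed $i$, we first replace $\operatorname{sign}$ by $\tanh(\cdot/s_i)$ with $s_i$ small, and then mollify $g_i$. By dominated convergence, the integral can be made to change by less than $1/i$.

Fix $\zeta\in C_c^\infty(B')$ with $0\le\zeta\le1$ and $c=\int\zeta>0$. For each $j$, let $g_i^j$ be given by Lemma 3.1 for the sequence $\gamma^j_{r_i}$. Combining (3.2) and (3.3), we get
$$\limsup_{i\to\infty}\int_{\{g_i^j\ne\gamma^j_{r_i}\}}\zeta\,dx'\le\frac CM.$$
Take $M$ so large that $(m-n)C/M\le c/2$. Let $Z_i\subset B'$ be the set where $g_i^j=\gamma^j_{r_i}$ for all $j$. Then $\liminf_i|Z_i|\ge c/2$, so $|Z_i\cap K_i|>0$ for large $i$.

Thus a subset of $K$ of positive measure lies on a $C^{1,1}$ graph. Such a graph is $C^2$-rectifiable, and we have a contradiction. ∎

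*Proof of Theorem 3.1.* Almost all of $\Sigma$ is covered by countably many $C^1$ submanifolds. Let $\Gamma$ be one of them and put $K=\Sigma\cap\Gamma$. By Proposition 3.1, it suffices to show that $\Gamma$ is Kato comparable at almost every $x_0\in K$.

We take $x_0$ to be a Lebesgue point of $A$ on $K$, at which the range of $A_0=A(x_0)$ is the tangent plane of $\Gamma$. We also require (2.1) at $x_0$ for the measures $|T|$, $\mathcal H^n\llcorner\Gamma$, $\mu$, $|Ew|$ and $|w|\mathcal L^m$. In the coordinates of Definition 3.2, put
$$T_r(Z)=r^{-n}T(rZ),\qquad\Gamma_r=\Gamma/r,\qquad w_r(x)=r\,w(rx),$$
and let $U=B'\times\{|x''|<1\}$. The choice of $x_0$ gives
$$|T_r-A_0\mathcal H^n\llcorner\Gamma_r|(U)\to0. \tag{3.4}$$

Applying (3.1) to $X(\cdot/r)$, we find
$$\int\nabla X:dT_r\le Cr\|X\|_\infty+\int|\nabla X||w_r|\,dx,\qquad(X\in C_c^1(U;\mathbb R^m)). \tag{3.5}$$
If $w\ne0$, then $n=m-1$ and $\mathcal L^m(K)=0$. In this case (2.1) gives
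$$\|w_r\|_{\mathrm{BD}(U)}\le r^{1-m}\int_{B(0,2r)}|w|\,dx+r^{2-m}|Ew|(B(0,2r))\to0.$$

Let $j,\zeta,r_i,\vartheta_i,g_i$ be as in Definition 3.2. Multiply $\zeta$ by a cut-off in $x''$ that equals one near zero, so that $0\le\zeta\in C_c^\infty(U)$. Let $e$ be the unit vector of the coordinate $x''_j$, and set
$$y_i=g_i(x')-x''_j,\qquad X_i=\zeta\,\vartheta_i(y_i)\nabla y_i.$$
Then $\nabla y_i\to-e$ uniformly, and
$$\nabla X_i=\zeta\vartheta_i'(y_i)\,\nabla y_i\otimes\nabla y_i+\vartheta_i(y_i)\nabla(\zeta\nabla y_i). \tag{3.6}$$

The fields $X_i$ are uniformly bounded, and $|\nabla X_i|\le C+C\zeta\vartheta_i'(y_i)$. By Lemma 2.2, the right side of (3.5) tends to zero for $X=X_i$ and $r=r_i$. The first term of (3.6) pairs nonnegatively with $T_{r_i}$. Dropping it, we obtain
$$\limsup_{i\to\infty}\int\vartheta_i(y_i)\big(\zeta\nabla^2y_i+\nabla y_i\otimes\nabla\zeta\big):dT_{r_i}\le0.$$

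This integrand is uniformly bounded. By (3.4), we may therefore replace $T_{r_i}$ with $A_0\mathcal H^n\llcorner\Gamma_{r_i}$. The term containing $\nabla\zeta$ vanishes in the limit, because $A_0\nabla y_i\to-A_0e=0$. On $\Gamma_{r_i}$ we have $y_i=g_i-\gamma^j_{r_i}$, and the area element tends uniformly to one. What remains is (3.2), with $A$ the restriction of $A_0$ to the tangent plane. ∎

### 3.3 Varifolds

In this subsection, $\Sigma$ is a countably $\mathcal H^n$-rectifiable Borel set and $\theta:\Sigma\to(0,\infty)$ is locally $\mathcal H^n$-integrable in $\Omega$. These data define an arbitrary rectifiable varifold.

**Corollary 3.1.** *Suppose that for some Radon measure $\mu$,*
$$\int_\Sigma\operatorname{div}_\Sigma X\;\theta\,d\mathcal H^n\le\int|X|\,d\mu,\qquad(X\in C^1_c(\Omega;\mathbb R^m)).$$
*Then $\Sigma$ is $C^2$-rectifiable.*

*Proof.* Apply Theorem 3.1 to $T=\theta P\,\mathcal H^n\llcorner\Sigma$, where $P(x)$ is the orthogonal projection onto the tangent plane. ∎

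For the anisotropic version, let $n=m-1$ and let $\nu$ be a unit normal to $\Sigma$. Let $F$ be a norm on $\mathbb R^m$ that is $C^2$ away from zero, with $\nabla^2F(\xi)$ positive definite on $\xi^\perp$. The first variation of $\int_\Sigma F(\nu)\theta\,d\mathcal H^{m-1}$ is $X\mapsto\int\nabla X:dT$, where
$$T=\theta B(\nu)\,\mathcal H^{m-1}\llcorner\Sigma,\qquad B(\nu)=F(\nu)I-\nu\otimes\nabla F(\nu).$$

**Corollary 3.2.** *If this first variation is a Radon measure, then $\Sigma$ is $C^2$-rectifiable.*

*Proof.* Statements (3.4) and (3.5) did not use symmetry or positivity. They hold here with $w=0$ and $A_0=\theta(x_0)B(e)$. We now test with
$$X_i=\zeta\vartheta_i(y_i)\nabla F(\nabla y_i).$$
For $\xi=\nabla y_i$, the coefficient of $\zeta\vartheta_i'(y_i)$ in $B(\nu):\nabla X_i$ is
$$F(\nu)F(\xi)-(\nu\cdot\nabla F(\xi))(\xi\cdot\nabla F(\nu)).$$
This is nonnegative, since $|a\cdot\nabla F(b)|\le F(a)$. We drop it and use (3.4) as before.

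We have $\nabla y_i\to-e$, and $\nabla F$ is odd while $\nabla^2F$ is even. Euler's identities $e\cdot\nabla F(e)=F(e)$ and $\nabla^2F(e)e=0$ give
$$B(e):(\nabla F(e)\otimes\nabla\zeta)=0,\qquad B(e):(\nabla^2F(e)\nabla^2y_i)=F(e)\,\nabla^2F(e):\nabla^2y_i.$$
Hence (3.2) holds with $A$ the restriction of $\nabla^2F(e)$ to $e^\perp$. Proposition 3.1 applies. ∎

## 4 Higher-order regularisers

From now on, $n=m-1$ and $\Omega$ is a bounded Lipschitz domain.

### 4.1 Inner variations with the second-order variable fixed

Given $u\in\mathrm{BV}(\Omega)$ and $w\in\mathrm{BD}(\Omega)$, we write $z=Du-w\mathcal L^m=\nu|z|$ and $T_z=(I-\nu\otimes\nu)|z|$. Then
$$T_z\llcorner J_u=|u^+-u^-|\,(I-\nu_u\otimes\nu_u)\,\mathcal H^{m-1}\llcorner J_u. \tag{4.1}$$

As in [12, 25], we deform $u$ by a flow, and as in [25], we keep $w$ fixed. The error involves the full gradient of $w$, which need not be a measure. We remove its skew part by adding a correction to $u$. The correction has the same purpose as the auxiliary function in the partial pushforward of [25], but it needs no regularity of $w$.

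**Lemma 4.1.** *Let $\Phi_t$ be the flow of $X\in C_c^\infty(\Omega;\mathbb R^m)$, and set*
$$b_t=\int_0^t(X\cdot w)\circ\Phi_s\,ds,\qquad\psi_t=u\circ\Phi_t-u+b_t.$$
*Then $\psi_t\in\mathrm{BV}(\Omega)$, and $b_t/t\to X\cdot w$ in $L^{m/(m-1)}$. Moreover,*
$$\liminf_{t\searrow0}\frac{|z|(\Omega)-|z+D\psi_t|(\Omega)}{t}\ge\int\nabla X:dT_z-2\int|X|\,d|Ew|-2\int|\nabla X||w|\,dx. \tag{4.2}$$
*If $w\in\mathrm{BV}(\Omega;\mathbb R^m)$, then (4.2) also holds with $b_t=0$ and with $|Dw|$ in place of $|Ew|$.*

*Proof.* The convergence of $b_t/t$ follows from $w\in L^{m/(m-1)}$. Write $\Phi^*a=(\nabla\Phi)^T(a\circ\Phi)$ for the pullback of a vector field. Extend it to measures by the change of variables formula, so that $\Phi^*Du=D(u\circ\Phi)$.

For smooth $w$, we have
$$\frac d{ds}\Phi_s^*w=\Phi_s^*\big((\nabla w)X+(\nabla X)^Tw\big),\qquad\nabla(X\cdot w)=(\nabla w)^TX+(\nabla X)^Tw.$$
Pull back the second identity, add it to the first, and integrate in $s$. This gives
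$$\Phi_t^*w-w+Db_t=2\int_0^t\Phi_s^*\big(Ew\,X+(\nabla X)^Tw\big)\,ds. \tag{4.3}$$
By mollification, (4.3) holds for every $w\in\mathrm{BD}(\Omega)$. In particular, $b_t\in\mathrm{BV}(\Omega)$.

The measure $z+D\psi_t$ is the sum of $\Phi_t^*z$ and the left side of (4.3). Changing variables, we find
$$|\Phi_t^*z|(\Omega)=|z|(\Omega)+t\int(\nu\cdot\nabla X\,\nu-\operatorname{div}X)\,d|z|+O(t^2).$$
The integral here equals $-\int\nabla X:dT_z$. The triangle inequality now yields (4.2).

If $w\in\mathrm{BV}$, we omit $b_t$. We then estimate $\|\Phi_t^*w-w\|_1$ directly from the formula for $\frac d{ds}\Phi_s^*w$. ∎

We also need the following standard estimates as $t\searrow0$, for $v\in\mathrm{BV}$ and $v\in L^2$ respectively:
$$\|v\circ\Phi_t-v\|_1\le t\int|X|\,d|Dv|+o(t), \tag{4.4}$$
$$\int v\,(v\circ\Phi_t-v)\le\frac12\int(v^2\circ\Phi_t-v^2)=-\frac t2\int v^2\operatorname{div}X+o(t). \tag{4.5}$$

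**Proposition 4.1.** *Let $\alpha>0$ and $\kappa,\Lambda\ge0$. Suppose that every bounded, compactly supported $\psi\in\mathrm{BV}(\Omega)$ satisfies*
$$\alpha\big(|z|(\Omega)-|z+D\psi|(\Omega)\big)\le\kappa\int u\psi\,dx+\Lambda\|\psi\|_1. \tag{4.6}$$
*If $\kappa>0$, suppose also that $u\in L^m(\Omega)$, or that $u\in L^2(\Omega)$ and $w\in\mathrm{BV}$. Then $J_u$ is $C^2$-rectifiable.*

*Proof.* The truncations of a BV function converge to it in the BV norm. Hence (4.6) extends to every compactly supported $\psi\in\mathrm{BV}$ with $\kappa u\psi\in L^1$. This includes the functions $\psi_t$ of Lemma 4.1, where we take $b_t=0$ if $w\in\mathrm{BV}$.

Insert $\psi_t$, divide by $t$, and use (4.2), (4.4) and (4.5). For $T=\alpha T_z+\frac\kappa2u^2I\,\mathcal L^m$, we obtain
$$\int\nabla X:dT\le\int|X|\,d\mu+2\alpha\int|\nabla X||w|\,dx,$$
where
$$\mu=2\alpha|Ew|+\Lambda|Du|+(\kappa|u|+\Lambda)|w|\,\mathcal L^m.$$
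This measure is finite by Hölder's inequality. If $w\in\mathrm{BV}$, we take $\mu=2\alpha|Dw|+\Lambda|Du|$ instead.

The inequality extends to $X\in C_c^1$ by approximation. Thus $T$ is an admissible stress. By (4.1), Theorem 3.1 applies with $\Sigma=J_u$. ∎

### 4.2 Total generalised variation

For the quadratic fidelity, we need to control the large values of $u$. Local boundedness for TGV is posed as an open question in [25], and we do not rely on it when $m\le3$.

**Lemma 4.2.** *Let $f\in L^\infty(\Omega)$, and let $u$ minimise $\frac12\|u-f\|_2^2+\alpha|Du-w|(\Omega)$. Put $N=\|f\|_\infty+1$ and $\hat u=(|u|-N)_+\operatorname{sign}u$. Then*
$$|D\hat u|(\Omega)\le2\int_{\{|u|\ge N\}}|w|\,dx.$$
*If $m=3$, then also $\|\hat u\|_3^2\le4\alpha\|w\|_{3/2}$.*

*Proof.* Let $\chi$ be Lipschitz, piecewise $C^1$, nondecreasing, and zero on $[-N,N]$. For small $t>0$, we have almost everywhere
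$$|(1-t\chi'(u))\nabla u-w|\le|\nabla u-w|-t\chi'(u)|\nabla u|+2t\chi'(u)|w|.$$
By the chain rule, $|D^s(u-t\chi(u))|=|D^su|-t|D^s\chi(u)|$. Moreover, $(u-f)\chi(u)\ge\hat u\chi(u)\ge0$. Comparing $u$ with $u-t\chi(u)$ and letting $t\searrow0$, we get
$$\int\hat u\,\chi(u)\,dx+\alpha|D\chi(u)|(\Omega)\le2\alpha\int\chi'(u)|w|\,dx.$$

The choice $\chi(u)=\hat u$ proves the first claim. For the second, take $\chi(u)=\hat uv_L$ with $v_L=\min\{|\hat u|,L\}$. Then $\chi'(u)\le2v_L$, and so $\|v_L\|_3^3\le4\alpha\|v_L\|_3\|w\|_{3/2}$. Let $L\to\infty$. ∎

**Theorem 4.1.** *Let $k\ge2$, and let $u\in\mathrm{BV}(\Omega)$ minimise $\mathcal F+\mathrm{TGV}^k_{\vec\alpha}$, with finite energy. Then $J_u$ is $C^2$-rectifiable in each of the following cases.*

*(i) $\mathcal F(u)=\int\phi(|f-u|)$, where $\phi$ is Lipschitz and $f\in L^1(\Omega)$. This includes $L^1$-TGV.*

*(ii) $\mathcal F(u)=\frac12\|\mathcal Ku-f\|_H^2$, where $H$ is a Hilbert space and $\mathcal K:L^1(\Omega)\to H$ is bounded and linear.*

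*(iii) $\mathcal F(u)=\int\phi(|f-u|)$, where $\phi$ is locally Lipschitz and $u,f\in L^\infty_{\rm loc}(\Omega)$.*

*(iv) $\mathcal F(u)=\frac12\|u-f\|_2^2$, where $f\in L^\infty(\Omega)$ and $m\le3$.*

*Proof.* Fix minimisers $w_j$ in (2.2), and put $w=w_1$. Then $u$ minimises $\mathcal F(u)+\alpha_0|Du-w|(\Omega)$. Compare $u$ with $u+t\psi$, for bounded and compactly supported $\psi\in\mathrm{BV}$. Convexity of the norm gives
$$\alpha_0\big(|z|(\Omega)-|z+D\psi|(\Omega)\big)\le\liminf_{t\searrow0}\frac{\mathcal F(u+t\psi)-\mathcal F(u)}t. \tag{4.7}$$

In cases (i) and (ii), this is (4.6) with $\kappa=0$. In case (iii), the same holds on every ball compactly contained in $\Omega$, which suffices. In case (iv), we have (4.6) with $\kappa=1$ and $\Lambda=\|f\|_\infty$. Here $u\in L^m(\Omega)$, by finiteness of the energy if $m=2$ and by Lemma 4.2 if $m=3$. Proposition 4.1 concludes the proof. ∎

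Case (ii) covers deconvolution with an $L^2$ kernel and reconstruction from finitely many Fourier samples. In none of the cases need $f$ have bounded variation.

### 4.3 Variants of TGV

Non-symmetric TGV, infimal convolution TV and the $L^q$ variants of [25] all have the form
$$R(u)=\min_w\ \alpha|Du-w|(\Omega)+\Psi(w),$$
with the minimum attained at some $w\in\mathrm{BV}(\Omega;\mathbb R^m)$.

**Corollary 4.1.** *Theorem 4.1 holds for every such regulariser, and case (iv) holds in every dimension.*

*Proof.* Inequality (4.7) is unchanged. Since $w\in\mathrm{BV}$, Proposition 4.1 requires only $u\in L^2$ in case (iv). ∎

## 5 Limiting behaviour of $L^2$-TGV

Theorem 4.1 shows that TGV removes every purely $C^2$-unrectifiable jump, however small the weight. We now show that it keeps all other jumps of the data as the weight vanishes. Let $f\in\mathrm{BV}(\Omega)\cap L^\infty(\Omega)$, and for $0<\lambda\le1$ let $u_\lambda$ solve
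$$\min_u\ \frac12\|u-f\|_2^2+\lambda\,\mathrm{TGV}^k_{\vec\alpha}(u).$$

**Theorem 5.1.** *Suppose that $m\le3$, or that $\sup_\lambda\|u_\lambda\|_\infty<\infty$. Let $\Gamma\subset\Omega$ be an oriented $C^2$ hypersurface, and let $\Gamma_0\subset\Gamma$ be compact. Then the one-sided traces satisfy*
$$\lim_{\lambda\searrow0}\int_{\Gamma_0}|u_\lambda^+-f^+|^2+|u_\lambda^--f^-|^2\,d\mathcal H^{m-1}=0.$$

*Proof.* We drop the index $\lambda$. Put $h=u-f$, let $w=w_1$ be as in (2.2), and let $N$ and $\hat u$ be as in Lemma 4.2. Comparing $u$ with $f$ and using (2.3), we get
$$\|h\|_2^2\le C\lambda,\qquad|z|(\Omega)+\|w\|_{\mathrm{BD}}\le C.$$

Since $|h|\ge1$ on $\{|u|\ge N\}$, the measure of this set tends to zero. We also have $|\hat u|\le|h|$. Lemma 4.2, applied with $\alpha=\lambda\alpha_0$, and Hölder's inequality therefore give $\|\hat u\|_{\mathrm{BV}}\to0$.

Next, $\|h\|_m\to0$. This is immediate if $m=2$, and it follows by interpolation if the solutions are uniformly bounded. If $m=3$, it follows from Lemma 4.2, because $h-\hat u$ is bounded by $2N$ and tends to zero in $L^2$.

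By (4.7) and truncation, the functions $\psi_t$ of Lemma 4.1 satisfy
$$\lambda\alpha_0\big(|z|(\Omega)-|z+D\psi_t|(\Omega)\big)\le\int h\,(h\circ\Phi_t-h)+\int h\,(f\circ\Phi_t-f)+\int h\,b_t.$$
We estimate the first integral by (4.5). In the second, we split $h=(h-\hat u)+\hat u$ and change variables in the part containing $\hat u$:
$$\int h\,(f\circ\Phi_t-f)\le2N\|f\circ\Phi_t-f\|_1+N\big\|(\hat u\circ\Phi_{-t})\det\nabla\Phi_{-t}-\hat u\big\|_1.$$
Put $S=\lambda\alpha_0T_z+\frac12h^2I\,\mathcal L^m$, so that $|S|(\Omega)\le C\lambda$. Dividing by $t$ and using (4.2) and (4.4), we obtain
$$\begin{aligned}\int\nabla X:dS\le{}&2N\int|X|\,d|Df|+\int|X||h||w|\,dx\\&+2\lambda\alpha_0\Big(\int|X|\,d|Ew|+\int|\nabla X||w|\,dx\Big)\\&+N\Big(\int|X|\,d|D\hat u|+\int|\operatorname{div}X||\hat u|\,dx\Big).\end{aligned} \tag{5.1}$$
By approximation, this holds for all $X\in C_c^1(\Omega;\mathbb R^m)$.

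By a finite covering, we may assume that $\Gamma_0$ lies in a cylinder $U\Subset\Omega$ in which $\Gamma$ is the graph of a $C^2$ function $\gamma$ with $|\nabla\gamma|\le1/4$. Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\Gamma_0$. Set
$$y=x_m-\gamma(x'),\qquad\vartheta_s=\tanh(\cdot/s),\qquad X=\zeta\vartheta_s(y)\nabla y.$$
Then $|X|\le2$, and $X=0$ on $\Gamma$.

We expand $\nabla X$ as in (3.6). Since $T_z$ is positive semidefinite and $|\nabla y|\ge1$, the left side of (5.1) is at least $\frac12\int\zeta\vartheta_s'(y)h^2-C_\zeta\lambda$. On the right side, we apply Lemma 2.2 to $w$ and to $\hat u$. Uniformly in $s$, this gives
$$\frac12\int\zeta\vartheta_s'(y)h^2\,dx\le4N|Df|(\operatorname{supp}\zeta\setminus\Gamma)+C_\zeta\big(\lambda+\|h\|_m+\|\hat u\|_{\mathrm{BV}}\big).$$

On almost every vertical line, the one-sided limits of $h$ at $\Gamma$ are its traces $h^\pm$ [3, Theorem 3.108]. The kernel $\vartheta_s'$ has unit mass on each half-line and concentrates at zero as $s\searrow0$. We let $s\searrow0$ using Fatou's lemma, and then let $\lambda\searrow0$:
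$$\limsup_{\lambda\searrow0}\int_{\Gamma_0}|h^+|^2+|h^-|^2\,d\mathcal H^{m-1}\le CN\,|Df|(\operatorname{supp}\zeta\setminus\Gamma).$$
Here $C$ does not depend on $\zeta$. The right side tends to zero as $\operatorname{supp}\zeta$ shrinks to $\Gamma_0$. ∎

**Corollary 5.1.** *Under the assumptions of Theorem 5.1, let $K\subset J_f$ be a Borel set with $\mathcal H^{m-1}(K)<\infty$. Then*
$$\lim_{\lambda\searrow0}\mathcal H^{m-1}(K\setminus J_{u_\lambda})=0\quad\Longleftrightarrow\quad K\text{ is }C^2\text{-rectifiable}.$$
*If $K$ is purely $C^2$-unrectifiable, then $\mathcal H^{m-1}(K\cap J_{u_\lambda})=0$ for every $\lambda$.*

*Proof.* The last claim is Theorem 4.1(iii) or (iv). Applied to the purely $C^2$-unrectifiable part of $K$, it also gives the forward implication.

Conversely, let $K$ be $C^2$-rectifiable. Outside a set of arbitrarily small measure, $K$ lies in finitely many compact pieces of $C^2$ hypersurfaces, and $|f^+-f^-|\ge\delta$ there for some $\delta>0$. By Theorem 5.1, the subset of this part on which $u_\lambda^+=u_\lambda^-$ has measure tending to zero. Almost every point at which the traces differ belongs to $J_{u_\lambda}$. ∎

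In particular, the class $C^2$ in Theorem 4.1(iv) is optimal. Every compact piece of a $C^2$ hypersurface appears, up to arbitrarily small measure, in the jump set of some solution.

## 6 Conclusion

The measure $T_z$ supplies the second-order information on edges that level sets supply for TV. Its positivity and the bound (3.1) are enough for $C^2$-rectifiability, and the same argument applies to varifolds with real multiplicity.

Our results have three limitations.

- For quadratic denoising with symmetric TGV in dimensions $m\ge4$, we need an integrability or boundedness assumption on the solution. Rectifiability holds if $u\in L^m$, which makes the product $uw$ integrable.
- Rectifiability is an almost-everywhere statement. It does not make $J_u$ a closed set or a manifold.
- We do not identify the mean curvature of the covering manifolds, as Menne does for integral varifolds [18]. For $L^1$-TGV, the experiments in [25] suggest that the curvature of new edges is fixed by the first-order weight. Proving this is the natural next step.
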